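\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[width=15cm,height=22cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}

\title{Limiting empirical distribution of permanental roots of random matrices.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The permanental roots of a matrix $A$ are the zeros of $\per(zI-A)$. In 2006 Fyodorov conjectured their limiting distribution for Ginibre, Haar unitary and Gaussian Hermitian matrices. We prove all three conjectures, and in the first and third we allow general entries with a finite fourth moment. For i.i.d.\ entries the limit is the circular law. For Haar unitary matrices it has density $\frac2\pi(1+|z|^2)^{-2}$ on the unit disk. For Wigner matrices it is the semicircle law on the imaginary axis. We also show that the permanent of a random sign matrix typically has modulus $\sqrt{n!}\exp(O(\sqrt n\log^3n))$, which sharpens the estimate $n^{n/2+o(n)}$ of Tao and Vu.
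\end{abstract}

\section{Introduction}
The permanent of an $n\times n$ matrix is $\per A=\sum_{\pi}\prod_iA_{i\pi(i)}$, where the sum runs over all permutations. The zeros of the monic polynomial $\per(zI-A)$ are called the permanental roots of $A$. Unlike eigenvalues, they depend on the basis and are not controlled by singular values. The usual tools of random matrix theory therefore do not apply to them.

\begin{example}
The matrices $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ are Hermitian, unitary and conjugate to each other. Their permanental polynomials are $z^2+1$ and $z^2$. Taking direct sums gives two sequences of matrices with the same eigenvalues and different limiting distributions of permanental roots.
\end{example}

\begin{definition}
For a polynomial $P$, let $\mathscr M(P)$ be the probability measure that gives equal mass to each zero, counted with multiplicity. For random polynomials $P_n$ we write $\mathscr M(P_n)\xrightarrow{w}\mu$ in probability (almost surely) if $\int f\,d\mathscr M(P_n)\to\int f\,d\mu$ in probability (almost surely) for every $f\in C_c^\infty(\C)$. The \emph{potential} of $\mu$ is $V(z)=\int\log|z-w|\,d\mu(w)$.
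\end{definition}

Three probability measures will occur as limits.
\begin{itemize}
\item $\mu_I$ is uniform on the unit disk. Its potential is $V_I(z)=\frac12(|z|^2-1)$ in the disk and $\log|z|$ outside.
\item $\mu_U$ has density $\frac2\pi(1+|z|^2)^{-2}$ on the unit disk. Its potential is $V_U(z)=\log\frac{1+|z|^2}2$ in the disk and $\log|z|$ outside.
\item $\mu_H$ is the law of $iY$, where $Y$ has density $\frac1{2\pi}\sqrt{4-y^2}$ on $[-2,2]$. Its potential is given by $V_H(w^{-1}-w)=-\log|w|-\frac12\Re w^2$ for $0<|w|\le1$.
\end{itemize}

Fyodorov \cite{F} computed one- and two-point correlation functions of permanental polynomials for the classical ensembles. On this basis he conjectured that the limiting root distribution is $\mu_I$ for the Ginibre ensemble, $\mu_U$ for the circular unitary ensemble, and $\mu_H$ for the Gaussian Hermitian ensembles. We know of no earlier proof of these conjectures.

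A second moment bounds a polynomial only from above. For the two planar limits one also needs a lower bound, accurate to a factor $e^{o(n)}$, at almost every point of the disk. The lower bounds known to us concern the single point $z=0$. For random sign matrices, Tao and Vu \cite{TV1} proved that the permanent typically has modulus $n^{n/2+o(n)}$. Kwan and Sauermann \cite{KS} proved the same for symmetric matrices, and Hunter, Kwan and Sauermann \cite{HKS} showed that each individual value has exponentially small probability. An error factor $n^{o(n)}$ is too large to determine the roots. For Gaussian entries, Aaronson and Arkhipov \cite{AA} computed the fourth moment of the permanent and conjectured a polynomial anti-concentration bound, a proof of which has been announced by Koehler and Leung \cite{KL}. Nezami \cite{N} studied moments of permanents of Gaussian matrices and of unitary minors.

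Our approach comes from the work of Kabluchko \cite{K} and Reddy \cite{R} on critical points of random polynomials. They identify the limit of the zeros through the potential at almost every point, and they obtain the lower bound there from the Kolmogorov--Rogozin inequality. Reddy's results show that a two-valued choice in each variable is enough randomness for this. The same turns out to be true for permanents.

\begin{theorem}\label{thm:iid}
Let $\xi$ be a complex random variable with $\E\xi=0$, $\E|\xi|^2=1$ and $\E|\xi|^4<\infty$. Let $X_n$ be an $n\times n$ matrix of independent copies of $\xi$, and let $P_n(z)=\per(zI-X_n/\sqrt n)$. Then $\mathscr M(P_n)\xrightarrow{w}\mu_I$ in probability. Moreover, for each $z\in\C$ there are $c,C>0$ such that
\[
\PP\Big(\big|\log|P_n(z)|-nV_I(z)\big|>C\sqrt n\log^3n\Big)\le Cn^{-c}.
\]
\end{theorem}

\begin{remark}
No density is assumed, so $\xi$ may be a random sign. At $z=0$ we get the following sharpening of the theorem of Tao and Vu. Its interest lies in non-Gaussian entries.
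\end{remark}

\begin{corollary}\label{cor:iid}
For $X_n$ as in Theorem \ref{thm:iid}, with probability $1-O(n^{-c})$,
\[
|\per X_n|=\sqrt{n!}\,\exp\big(O(\sqrt n\log^3n)\big).
\]
\end{corollary}

The eigenvalues of a unitary matrix lie on the unit circle, but the permanental roots of a typical one fill the disk.

\begin{theorem}\label{thm:cue}
Let $U_n$ be Haar distributed on $U(n)$, and let $P_n(z)=\per(zI-U_n)$. Then $\mathscr M(P_n)\xrightarrow{w}\mu_U$ almost surely. Moreover, for each $z\in\C$ there is $C>0$ such that
\[
\PP\Big(\big|\log|P_n(z)|-nV_U(z)\big|>C\sqrt n\log n\Big)\le Cn^{-2}.
\]
\end{theorem}

\begin{corollary}\label{cor:cue}
With probability $1-O(n^{-2})$ we have $|\per U_n|=2^{-n}\exp(O(\sqrt n\log n))$.
\end{corollary}

The last theorem includes the GOE and the GUE.

\begin{theorem}\label{thm:wig}
Let $H_n$ be an $n\times n$ Hermitian matrix whose entries on and above the diagonal are independent. Suppose that those above the diagonal are copies of a variable $\xi$ as in Theorem \ref{thm:iid}, and that those on the diagonal are copies of a real variable with mean $0$ and finite variance. Let $P_n(z)=\per(zI-H_n/\sqrt n)$. Then $\mathscr M(P_n)\xrightarrow{w}\mu_H$ almost surely.
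\end{theorem}

The almost sure statements hold for any joint law of the matrices of different sizes. We expect that Theorem \ref{thm:iid} can be strengthened as follows, but we do not prove this.

\begin{conjecture}
In Theorem \ref{thm:iid}, the convergence $\mathscr M(P_n)\xrightarrow{w}\mu_I$ holds almost surely, and without the fourth moment assumption.
\end{conjecture}

\section{Proofs of Corollaries \ref{cor:iid} and \ref{cor:cue}.}
\begin{proof}[Proof of Corollary \ref{cor:iid}]
We have $|\per X_n|=n^{n/2}|P_n(0)|$ and $V_I(0)=-\frac12$. By Stirling's formula, $\log\sqrt{n!}=\frac n2\log n-\frac n2+O(\log n)$. Now apply Theorem \ref{thm:iid} at $z=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cue}]
Apply Theorem \ref{thm:cue} at $z=0$, where $V_U(0)=-\log2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:iid}, \ref{thm:cue} and \ref{thm:wig}.}
\subsection{Outline of proofs.}
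Throughout, $n$ is large. The positive constants $c,C$ may depend on $z$ and on the laws of the entries, and may change from line to line. Let $\mu$ be one of the three measures above and let $V$ be its potential, which is continuous. For random monic polynomials $P_n$ of degree $n$, put $u_n=\frac1n\log|P_n|$. As in \cite{K,R}, we reduce the problem to three statements.
\begin{itemize}
\item[(A1)] For a.e.\ $z$ we have $\E|P_n(z)|^2\le Cne^{2nV(z)}$, and this bound holds uniformly on $|z|=3$.
\item[(A2)] For a.e.\ $z$ and every $\epsilon>0$, $\PP(u_n(z)<V(z)-\epsilon)\to0$.
\item[(A3)] Almost surely, on every disk, the sequence $u_n$ is bounded in $L^2$ and uniformly bounded above.
\end{itemize}

\begin{lemma}\label{lem:pot}
Assume (A1). Then (A3) holds. If (A2) also holds, then $\mathscr M(P_n)\xrightarrow{w}\mu$ in probability, and the convergence is almost sure when the probabilities in (A2) are summable. If $\mu=\mu_H$, then (A1) alone gives almost sure convergence.
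\end{lemma}
\begin{proof}
Markov's inequality, the Borel--Cantelli lemma and Fubini's theorem show that almost surely
\begin{equation}\label{eq:limsup}
\limsup_n u_n(z)\le V(z)\quad\text{for a.e.\ }z.
\end{equation}
They also show that the mean of $|P_n|^2$ over $|z|=3$ is eventually at most $C^n$. If $\lambda_1,\dots,\lambda_n$ are the zeros of $P_n$, the mean of $u_n$ over this circle is $\frac1n\sum_i\log\max(3,|\lambda_i|)$. Hence $\frac1n\sum_i\log_+|\lambda_i|$ is almost surely bounded. On a fixed disk, both the $L^2$ norm and the supremum of $\log|\cdot-\lambda|$ are at most $C(1+\log_+|\lambda|)$. This proves (A3).

For $f\in C_c^\infty(\C)$, with $m$ denoting Lebesgue measure,
\[
\int f\,d\mathscr M(P_n)-\int f\,d\mu=\frac1{2\pi}\int(u_n-V)\Delta f\,dm .
\]
Under (A2), the integrand tends to $0$ in probability at a.e.\ point. By \cite[Lemma 3.1]{TV2}, if random functions on a finite measure space tend to $0$ in probability at a.e.\ point and have tight $L^2$ norms, then their integrals tend to $0$ in probability. This gives the first convergence. In the summable case, almost surely $u_n\to V$ a.e., and (A3) upgrades this to convergence in $L^1_{\rm loc}$.

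For $\mu_H$ we use a classical argument for asymptotically extremal polynomials (compare \cite{BSS}). Fix an outcome for which (A3) and \eqref{eq:limsup} hold. Every subsequence of $u_n$ has a further subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $u$ \cite[Theorem 4.1.9]{H}. We have $u\le V$ a.e., and hence everywhere. On a circle $|z|=R>2$, the mean of $u_n$ is at least $\log R$ and the mean of $V$ equals $\log R$. So $u=V$ a.e.\ on $3<|z|<4$. Thus $u-V$ is subharmonic on the connected set $\C\setminus[-2i,2i]$ and attains its maximum $0$ there. It must vanish on that set, so $u_n\to V$ in $L^1_{\rm loc}$.
\end{proof}

We prove (A2) in two stages. First we show that the fourth moment of $P_n(z)$ exceeds the square of the second moment by at most a power of $n$. The Paley--Zygmund inequality
\begin{equation}\label{eq:PZ}
\PP\big(|W|^2\ge\tfrac12\E|W|^2\big)\ge\frac{(\E|W|^2)^2}{4\,\E|W|^4}
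\end{equation}
then gives the desired lower bound with probability $n^{-C}$. In the second stage, anti-concentration in individual rows or columns raises this probability to $1-o(1)$, at the cost of a factor $e^{o(n)}$.

\paragraph{Kolmogorov--Rogozin inequality} \cite[Theorem 6.1, Corollary 1]{E}. For a complex random variable $W$, let $Q(W,\delta)=\sup_{a\in\C}\PP(|W-a|\le\delta)$. There is an absolute constant $C$ such that, for independent $W_i$ and $\delta>0$,
\begin{equation}\label{eq:KR}
Q\Big(\sum_iW_i,\delta\Big)\le C\Big(\sum_i\big(1-Q(W_i,\delta)\big)\Big)^{-1/2}.
\end{equation}

Moments are computed from generating functions, in the spirit of \cite{F}. For a power series $G$, write $[G]$ for the coefficient of the product of all its variables, each to the first power. Then
\begin{equation}\label{eq:coef}
\per A=\Big[\exp\Big(\sum_{i,j}A_{ij}x_iy_j\Big)\Big].
\end{equation}
When computing $[G]$ we may set the square of every variable equal to zero. In moment computations we replace the random matrix by its negative, which preserves all hypotheses.

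\subsection{Proof of Theorem \ref{thm:iid}}
Write $V=V_I$, and note that $e^{2V(z)}=\max_{t\ge0}(|z|^2+t)e^{-t}$. With $\lambda=1-1/n$, it follows that
\begin{equation}\label{eq:tilt}
(|z|^2+s)^n\le\lambda^{-n}(|z|^2+\lambda s)^n\le4e^{2nV(z)}e^{n\lambda s}\qquad(s\ge0).
\end{equation}

\begin{lemma}\label{lem:iidmom}
For every $z$,
\[
e^{-1}e^{2nV(z)}\le\E|P_n(z)|^2\le4ne^{2nV(z)},\qquad\E|P_n(z)|^4\le Cn^6e^{4nV(z)}.
\]
\end{lemma}
\begin{proof}
Distinct multilinear monomials in the entries are orthonormal. Therefore
\[
\E|P_n(z)|^2=\sum_k\binom nk|z|^{2(n-k)}\frac{k!}{n^k}=n\int_0^\infty(|z|^2+t)^ne^{-nt}\,dt .
\]
The upper bound follows from \eqref{eq:tilt}. For the lower bound, integrate over $[t_0,t_0+1/n]$, where $t_0$ maximizes $(|z|^2+t)e^{-t}$.

For the fourth moment, let $(z_1,\dots,z_4)=(z,z,\bar z,\bar z)$ and $(\xi_1,\dots,\xi_4)=(\xi,\xi,\bar\xi,\bar\xi)$. For $B\subset\{1,2,3,4\}$, let $\kappa_B$ be the joint cumulant of $(\xi_a)_{a\in B}$. Modulo the squares $t_a^2$,
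\[
\E\exp\Big(\sum_a\xi_at_a\Big)=\exp\Big(\sum_{|B|\ge2}\kappa_B\prod_{a\in B}t_a\Big).
\]
Apply \eqref{eq:coef} to the four factors of $|P_n(z)|^4$, using variables $x_{ia},y_{ia}$ for the $a$-th factor. Write $x_{iB}=\prod_{a\in B}x_{ia}$, and similarly $y_{iB}$. By independence of the entries,
\[
\E|P_n(z)|^4=\Big[\exp\Big(\sum_{i,a}z_ax_{ia}y_{ia}+\sum_{|B|\ge2}\kappa_Bn^{-|B|/2}\sum_ix_{iB}\sum_jy_{jB}\Big)\Big].
\]
This is a polynomial in the $z_a$ and $\kappa_B$ with nonnegative coefficients. We therefore get an upper bound by replacing $z_a$ with $|z|$, and $\kappa_B$ with a positive constant $k_B\ge|\kappa_B|$. We can take $k_B=1$ when $|B|=2$.

Let $q_B$ be independent circular complex Gaussians with $\E|q_B|^2=k_Bn^{-|B|/2}$. For such a variable $q$ we have $\exp(\alpha\beta\,\E|q|^2)=\E\exp(q\alpha+\bar q\beta)$. After this substitution the exponent is a sum over $i$, so the coefficient factorizes:
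\[
\E|P_n(z)|^4\le\E\,\Omega^n,\qquad\Omega=\sum_{A\subset\{1,2,3,4\}}|z|^{4-|A|}|h_A|^2 .
\]
Here $h_A$ is the sum of $\prod_Bq_B$ over the partitions of $A$ into blocks $B$ of size at least two, and $h_\emptyset=1$. Put
\[
t=\tfrac12\sum_{|B|=2}|q_B|^2,\qquad w=\sum_{|B|=3}|q_B|^2,\qquad v=|q_{\{1,2,3,4\}}| .
\]
Then $|h_{\{1,2,3,4\}}|\le t+v$ and $|z|w\le|z|^2w^{2/3}+w^{4/3}$. Hence
\[
\Omega\le|z|^4+2|z|^2t+|z|w+(t+v)^2\le\big(|z|^2+t+v+w^{2/3}\big)^2 .
\]
By \eqref{eq:tilt},
\[
\E\,\Omega^n\le16e^{4nV(z)}\,\E e^{2n\lambda t}\;\E e^{2nv}\;\E e^{2nw^{2/3}}.
\]
The first expectation equals $(1-\lambda)^{-6}=n^6$. The other two are finite and do not depend on $n$.
\end{proof}

The next lemma is the main step. Steps 2 and 3 of its proof adapt the endgame of Tao and Vu \cite{TV1} to general shifted entries. Step 1 replaces the part of their argument that loses a factor $n^{o(n)}$.

\begin{lemma}\label{lem:amp}
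Let $M=X_n+D$, where $D$ is deterministic with entries of modulus at most $n$. If $L>0$ and $\PP(|\per M|\ge L)\ge n^{-7}$, then
\[
\PP\big(|\per M|<L\exp(-C\sqrt n\log^3n)\big)\le Cn^{-c},
\]
where $c$ and $C$ depend only on the law of $\xi$.
\end{lemma}
\begin{proof}
Since $\xi$ is not constant, we can fix $r,\rho\in(0,1)$ with $Q(\xi,r)\le\rho$. Write $M_{R,S}$ for the submatrix with rows $R$ and columns $S$, and $[j]=\{1,\dots,j\}$.

Condition on the rows in $R$. Let $|S|=|R|$, let $i\notin R$, and let $E$ be a set of columns disjoint from $S$. The sets $S$ and $E$ may depend on the exposed rows. For $b\in E$,
\[
\per M_{R\cup\{i\},S\cup\{b\}}=M_{ib}\per M_{R,S}+\beta_b,
\]
where $\beta_b$ involves row $i$ only through its entries in the columns $S$. Conditioning on those entries too, and using independence over $b$, we get
\begin{equation}\label{eq:grow}
\PP\big(|\per M_{R\cup\{i\},S\cup\{b\}}|<r|\per M_{R,S}|\text{ for all }b\in E\ \big|\text{ rows in }R\big)\le\rho^{|E|}.
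\end{equation}

\emph{Step 1: a large minor.} Let $k=\lceil\sqrt n\log n\rceil$ and $h=\lceil C_1k\log n\rceil$, where $C_1\ge2$ is chosen so that $\rho^h\le n^{-2k}$. Put $R_0=[n-h]$ and $\Phi(R)=\max_{|S|=|R|}|\per M_{R,S}|$.

Let $\mathcal A$ be the compact set of matrices whose permanent has modulus at least $L$ and whose entries have modulus at most $n^5$. By Chebyshev's inequality, $\PP(M\in\mathcal A)\ge n^{-7}-4n^{-8}\ge n^{-8}$. Let $d$ be the least number of rows in which $M$ differs from a member of $\mathcal A$. Changing one row changes $d$ by at most $1$, so McDiarmid's inequality \cite{M} gives
\[
\PP(\pm(d-\E d)\ge t)\le e^{-2t^2/n}.
\]
Since $\PP(d=0)\ge n^{-8}$, we have $\E d\le2\sqrt{n\log n}$. Hence $\PP(d>k)\le1/n$.

Suppose that $M$ agrees with $M'\in\mathcal A$ outside a set $J$ of at most $k$ rows. Expanding $\per M'$ along the rows outside $R_0\setminus J$, one at a time, gives
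\[
L\le n^{6(k+h)}\Phi(R_0\setminus J).
\]
The set $J$ depends on $M$, so we restore its rows by a union bound. By \eqref{eq:grow}, for fixed $R\subset R_0$ and $i\in R_0\setminus R$, the inequality $\Phi(R\cup\{i\})\ge r\Phi(R)$ fails with probability at most $\rho^h\le n^{-2k}$. There are at most $k(n+1)^k$ such pairs $(R,i)$ with $|R_0\setminus R|\le k$. With probability at least $1-1/n$, the inequality holds for all of them. Consequently
\begin{equation}\label{eq:minor}
\PP\big(\Phi(R_0)\ge L_h\big)\ge1-2/n,\qquad L_h:=Lr^kn^{-6(k+h)}.
\end{equation}
The event in \eqref{eq:minor} depends only on the first $n-h$ rows. We condition on these rows, assume that the event holds, and expose the remaining rows in order.

For a set $T$ of $j\le h$ columns, put $p(T)=\per M_{[n-j],[n]\setminus T}$. Let $L_j=L_h(r^2/2n^2)^{h-j}$, and call $T$ \emph{heavy} if $|p(T)|\ge L_j$. There is a heavy set $T_h$ of size $h$. It suffices to show that $\emptyset$ is heavy with probability $1-O(n^{-c})$, because $L_0\ge L\exp(-C\sqrt n\log^3n)$.

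\emph{Step 2: many disjoint heavy sets.} Let $\gamma=(1-\rho)/4$, $\ell=\lfloor\log n/(5\log(1/\gamma))\rfloor$ and $N=\lfloor\sqrt n\rfloor$. Choose $N$ disjoint subsets of $T_h$, each of size $2\ell$, and let $B$ be one of them.

We construct heavy sets $T_h\supset T_{h-1}\supset\dots\supset T_\ell$ as follows. Given $T_j$, expose the next row and remove one element of $T_j$ so that the result is heavy. Take this element outside $B$ whenever possible. If no removal gives a heavy set, stop. By \eqref{eq:grow}, the probability of stopping before reaching $T_\ell$ is at most $\sum_{j>\ell}\rho^j\le C\rho^\ell$.

Call a step a \emph{miss} if it removes an element of $B$ although $T_j\setminus B\neq\emptyset$. While $|T_j\setminus B|=u\ge1$, each step is a miss with conditional probability at most $\rho^u$, again by \eqref{eq:grow}. So, given the past, the number of misses at the value $u$ is at least $y$ with probability at most $\rho^{uy}$. The total number $Y$ of misses therefore satisfies
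\[
\E\rho^{-Y/2}\le\prod_{u\ge1}\frac{1-\rho^u}{1-\rho^{u-1/2}}\le C .
\]
If we reach $T_\ell$ and $T_\ell\not\subset B$, then more than $\ell$ elements of $B$ have been removed, each in a miss. Thus $B$ contains a heavy set of size $\ell$ with probability at least $1-C\rho^{\ell/2}$. By Markov's inequality, with probability $1-O(n^{-c})$ there are at least $N/2$ disjoint heavy sets of size $\ell$.

\emph{Step 3: the last rows.} Let $2\le j\le\ell$. Suppose that the first $n-j$ rows give disjoint heavy sets $S_1,\dots,S_K$ of size $j$, where $K\ge n^{1/4}$. We claim that, with conditional probability $1-O(n^{-1/16})$, there are at least $\gamma K$ disjoint heavy sets of size $j-1$.

Pick $b_i\in S_i$, and let $\xi^{(1)},\dots,\xi^{(n)}$ be the next row of $X_n$. Expanding along this row gives
\[
Y_i:=p(S_i\setminus\{b_i\})=\alpha_i+\sum_ba_{ib}\xi^{(b)},\qquad|a_{ib_i}|\ge L_j,
\]
where $\alpha_i$ and $a_{ib}$ are determined by the earlier rows. Say that $b$ is \emph{relevant} for $i$ if $|a_{ib}|\ge rL_j/2n^2$. Call $i$ \emph{rich} if at least $n^{1/8}$ columns are relevant for it.

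If $b$ is relevant for $i$, then $Q(a_{ib}\xi^{(b)},L_{j-1})\le\rho$. So for rich $i$, \eqref{eq:KR} gives $\PP(|Y_i|<L_{j-1})\le Cn^{-1/16}$. If at least $K/2$ indices are rich, the claim follows from Markov's inequality.

Otherwise consider only the indices that are not rich, of which there are at least $K/2$. Obtain $Y_i'$ from $Y_i$ by deleting the irrelevant terms $a_{ib}\xi^{(b)}$, and put
\[
\mathcal E_i=\{|Y_i'|>rL_j\},\qquad Z_i=\mathbf 1_{\mathcal E_i}-\PP\big(\mathcal E_i\mid\xi^{(b)},\,b\ne b_i\big).
\]
The conditional probability here is at least $1-\rho$. If $b_i$ is not relevant for $i'$, then $Z_{i'}$ does not depend on $\xi^{(b_i)}$, and so $\E Z_iZ_{i'}=0$. The $b_i$ are distinct, so at most $Kn^{1/8}$ ordered pairs $(i,i')$ remain. Hence $\E(\sum_iZ_i)^2\le Kn^{1/8}$.

By Chebyshev's inequality, at least $\gamma K$ of the events $\mathcal E_i$ occur, with probability $1-O(n^{-1/8})$. Also $\max_b|\xi^{(b)}|\le n$ with probability at least $1-1/n$. In that case $|Y_i-Y_i'|\le rL_j/2$, so $\mathcal E_i$ implies $|Y_i|\ge rL_j/2\ge L_{j-1}$. This proves the claim.

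Since $\gamma^\ell N/2\ge n^{1/4}$, we can apply the claim for $j=\ell,\dots,2$. With probability $1-O(n^{-c})$, the first $n-1$ rows then give at least $n^{1/4}$ heavy singletons. Finally, $\per M=\sum_bM_{nb}\,p(\{b\})$. By \eqref{eq:KR}, the conditional probability that $|\per M|<L_0$ is at most $Cn^{-1/8}$.
\end{proof}

Lemma \ref{lem:iidmom} gives (A1), and it gives $|P_n(z)|\le ne^{nV(z)}$ with probability at least $1-4/n$. Combined with \eqref{eq:PZ}, it also gives
\[
\PP\big(|P_n(z)|\ge\tfrac13e^{nV(z)}\big)\ge cn^{-6}\ge n^{-7}.
\]
Apply Lemma \ref{lem:amp} with $D=-z\sqrt n\,I$ and $L=\frac13n^{n/2}e^{nV(z)}$. This proves the pointwise estimate in Theorem \ref{thm:iid}, and hence (A2). Lemma \ref{lem:pot} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:cue}}
Write $U=U_n$ and $V=V_U$. Now $e^{2V(z)}=\max_{0\le t\le1}(|z|^2+t)(1-t)$, and the maximum is attained at some $t_0\le\frac12$. The identity \eqref{eq:dual} below is a form of Zirnbauer's colour--flavour transformation \cite{Z}. The second moment was computed in \cite{F}.

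\begin{lemma}\label{lem:cuemom}
For every $z$,
\[
ce^{2nV(z)}\le\E|P_n(z)|^2\le Cne^{2nV(z)},\qquad\E|P_n(z)|^4\le Cn^4e^{4nV(z)},
\]
with constants that are locally uniform in $z$.
\end{lemma}
\begin{proof}
Let $m\in\{1,2\}$, and let $W$ be the upper left $m\times m$ corner of $U$. We first show that
\begin{equation}\label{eq:dual}
\E|P_n(z)|^{2m}=\E\Big(\sum_{S,T\subset[m],\ |S|=|T|}|z|^{2(m-|S|)}|\per W_{S,T}|^2\Big)^n .
\end{equation}
Consider the entire function $\Psi(A,B)=\E\exp(\tr UA+\tr U^*B)$. Invariance of Haar measure gives $\Psi(A,B)=\Psi(gAh,h^{-1}Bg^{-1})$ for unitary $g,h$. By analyticity this holds for all invertible $g,h$. It follows by continuity that $\Psi(A,B)=\Psi(AB,I)$, and this function is invariant under conjugation of $AB$. So $\Psi(A,B)$ depends only on the characteristic polynomial of $AB$.

Let $x,y,\tilde x,\tilde y$ be $n\times m$ matrices of variables. By \eqref{eq:coef},
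\[
\E|P_n(z)|^{2m}=\big[\exp(z\tr x^Ty+\bar z\tr\tilde x^T\tilde y)\,\Psi(yx^T,\tilde x\tilde y^T)\big].
\]
The matrix $yx^T\tilde x\tilde y^T$ has the same nonzero eigenvalues, with multiplicity, as the $m\times m$ matrix $(\tilde x^Tx)(y^T\tilde y)$. Padding $\tilde x^Tx$ and $y^T\tilde y$ with zeros, we obtain
\[
\Psi(yx^T,\tilde x\tilde y^T)=\E\exp\sum_{i=1}^n\sum_{a,b\le m}\big(W_{ab}x_{ia}\tilde x_{ib}+\overline{W}_{ab}y_{ia}\tilde y_{ib}\big).
\]
The coefficient now factorizes over $i$, and each factor is the sum in \eqref{eq:dual}.

The corner $W$ has density proportional to $\det(I-W^*W)^{n-2m}$ on the set of contractions \cite[Section 3.8]{For}. For $m=1$ this gives
\[
\E|P_n(z)|^2=(n-1)\int_0^1(|z|^2+t)^n(1-t)^{n-2}\,dt .
\]
The upper bound is immediate, and the lower bound follows by integrating over $[t_0,t_0+1/n]$.

For $m=2$, integrating over $\|W\|\le n^{-1/2}$ shows that the normalizing constant of the density is at most $Cn^4$. Put $t=\frac12\sum_{a,b}|W_{ab}|^2\in[0,1]$. Then $|\per W|\le t$ and $\det(I-W^*W)\le(1-t)^2$. The sum in \eqref{eq:dual} is $|z|^4+2|z|^2t+|\per W|^2\le(|z|^2+t)^2$. Therefore
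\[
\E|P_n(z)|^4\le Cn^4\max_{0\le t\le1}(|z|^2+t)^{2n}(1-t)^{2n-8}\le Cn^4e^{4nV(z)}.\qedhere
\]
\end{proof}

The columns of $U$ are dependent, so we resample them two at a time. For $i<j$, let $R$ be Haar distributed on the copy of $U(2)$ that acts on coordinates $i$ and $j$, and put
\[
\mathcal V_{ij}(f)=\E_U\Var_Rf(UR).
\]
The next lemma is the spectral gap inequality for the unitary version of Kac's walk. We include a proof, which follows the induction of Carlen, Carvalho and Loss \cite{CCL}.

\begin{lemma}\label{lem:gap}
For every $n\ge2$ and every real $f\in L^2(U(n))$, we have $\Var f\le\frac3{n+1}\sum_{i<j}\mathcal V_{ij}(f)$.
\end{lemma}
\begin{proof}
For $n=2$ this is an equality. Let $n\ge3$ and $\E f=0$. Let $v_k$ be the $k$-th column of $U$, and put $f_k=\E[f\mid v_k]=\phi_k(v_k)$. Given $v_k$, the matrix $U$ is uniform on a coset of $U(n-1)$. Applying the induction hypothesis on this coset and summing over $k$ gives
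\begin{equation}\label{eq:ind}
n\|f\|^2-\sum_k\|f_k\|^2\le\frac{3(n-2)}n\sum_{i<j}\mathcal V_{ij}(f).
\end{equation}

For a function $\phi$ on the unit sphere of $\C^n$, let $K\phi(v)$ be its mean over the unit sphere of $v^\perp$. The operator $K$ commutes with $U(n)$. It therefore acts as a scalar on each of the irreducible, pairwise inequivalent spaces of spherical harmonics of bidegree $(p,q)$ \cite[Chapter 12]{Ru}. Averaging over phases shows that the scalar is $0$ if $p\ne q$. For $p=q$, test $K$ on $\phi(w)=(w_1\bar w_2)^p$ at $v=(e_1+e_2)/\sqrt2$. This gives the scalar $(-1)^p/\binom{n+p-2}p$. So, on functions of mean zero, the eigenvalues $\kappa$ of $K$ lie in $[-\frac1{n-1},\frac2{n(n-1)}]$.

For $k\ne l$ we have $\langle f_k,f_l\rangle=\langle\phi_k,K\phi_l\rangle$. With $\phi=\sum_k\phi_k$, it follows that
\[
\Big\|\sum_kf_k\Big\|^2=\sum_k\langle\phi_k,(1-K)\phi_k\rangle+\langle\phi,K\phi\rangle .
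\]
On an eigenspace with eigenvalue $\kappa$, the right side is at most $\max(1-\kappa,1+(n-1)\kappa)\sum_k\|\phi_k\|^2$. Thus $\|\sum_kf_k\|^2\le(1+\frac2n)\sum_k\|f_k\|^2$. Since $\sum_k\|f_k\|^2=\langle f,\sum_kf_k\rangle$, the Cauchy--Schwarz inequality gives $\sum_k\|f_k\|^2\le(1+\frac2n)\|f\|^2$. The left side of \eqref{eq:ind} is therefore at least $\frac{(n-2)(n+1)}n\|f\|^2$, which completes the induction.
\end{proof}

\begin{lemma}\label{lem:conc}
For all $z\in\C$, $a\in\mathbb R$ and $t>0$,
\[
\PP\big(\log|P_n(z)|\ge a+t\sqrt n\big)\;\PP\big(\log|P_n(z)|\le a\big)\le Ce^{-ct}.
\]
\end{lemma}
\begin{proof}
Fix $U$ and $i<j$. The permanent is linear in each column, so $g(R)=\per(zI-UR)$ is a polynomial of degree at most two in the entries of $R\in U(2)$. We claim that, unless $g\equiv0$,
\begin{equation}\label{eq:neg}
\E_R|g(R)|^{-1/5}\le C(\sup|g|)^{-1/5},
\end{equation}
with an absolute constant. Write
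\[
R=e^{i\alpha}\begin{pmatrix}e^{i\beta}\cos\theta&e^{i\gamma}\sin\theta\\-e^{-i\gamma}\sin\theta&e^{-i\beta}\cos\theta\end{pmatrix}.
\]
Haar measure has a bounded density in these four angles, and $g$ is a trigonometric polynomial of degree at most two in each. For a polynomial $G$ of degree at most four in one variable, factorization and H\"older's inequality give $\int_0^{2\pi}|G(e^{i\theta})|^{-1/5}d\theta\le C|b|^{-1/5}$ for every coefficient $b$ of $G$. Applying this in each angle in turn gives the same bound for every coefficient of $g$. The largest coefficient has modulus at least $5^{-4}\sup|g|$, and \eqref{eq:neg} follows.

Let $F(U)=\max(\log|\per(zI-U)|,a-1)$, which is a bounded function. By \eqref{eq:neg}, the nonnegative variable $Y=\sup_{R'}F(UR')-F(UR)$ satisfies $\E_Re^{Y/5}\le C$. If $g\equiv0$, then $Y=0$. Hence, for $|s|\le\frac1{20}$,
\[
\Var_R(e^{-sY})\le s^2\,\E_R\big[Y^2e^{Y/10}\big]\le Cs^2,\qquad\E_Re^{-2sY}\ge e^{-\E_RY/10}\ge c .
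\]
It follows that $\mathcal V_{ij}(e^{sF})\le Cs^2\E e^{2sF}$. Lemma \ref{lem:gap} then gives
\[
\Var(e^{sF})\le C_0ns^2\,\E e^{2sF}.
\]

We finish with the iteration of Aida and Stroock \cite{AS}. Let $\Lambda(s)=\log\E e^{s(F-\E F)}$. Take $s_0=c/\sqrt n\le\frac1{20}$ with $C_0ns_0^2\le\frac12$. For $|s|\le s_0$, the last inequality implies $\Lambda(2s)\le2\Lambda(s)+2C_0ns^2$. Since $\Lambda(s)=O(s^2)$ as $s\to0$, iterating gives $\Lambda(\pm2s_0)\le2$. So $\E e^{2s_0F}\,\E e^{-2s_0F}\le e^4$. Apply Markov's inequality to each factor. Replacing $\log|P_n(z)|$ by $F$ does not change either event in the statement.
\end{proof}

Lemma \ref{lem:cuemom} gives (A1), and it gives $|P_n(z)|\le n^2e^{nV(z)}$ with probability at least $1-Cn^{-3}$. Combined with \eqref{eq:PZ}, it gives $\PP(\log|P_n(z)|\ge nV(z)-C)\ge cn^{-4}$. By Lemma \ref{lem:conc},
\[
\PP\big(\log|P_n(z)|\le nV(z)-C-t\sqrt n\big)\le Cn^4e^{-ct}.
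\]
Taking $t$ to be a large multiple of $\log n$ proves the pointwise estimate in Theorem \ref{thm:cue}. Hence (A2) holds with summable probabilities, and Lemma \ref{lem:pot} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:wig}}
By Lemma \ref{lem:pot} it suffices to prove (A1). We use the permanental analogue of the generating function that G\"otze and K\"osters \cite{GK} found for characteristic polynomials.

\begin{lemma}\label{lem:egf}
Let $a\in\C$, and put $f_k=\E|\per(aI+H_k)|^2$ and $f_0=1$. For $|x|<1$,
\[
\sum_{k\ge0}\frac{f_k}{k!}x^k=\exp\Big((\Re a)^2\frac x{1-x}+(\Im a)^2\frac x{1+x}+G(x)\Big),
\]
where $G$ is analytic and $|G(x)|\le C+3\log\frac1{1-|x|}$, with $C$ independent of $a$.
\end{lemma}
\begin{proof}
Transposition preserves permanents, so $f_k=\E[\per(aI+H_k)\per(\bar aI+H_k)]$. Expand this as a sum over pairs of permutations $(\pi,\pi')$. Each term factorizes over the orbits of the group generated by $\pi$ and $\pi'$. By the exponential formula, the series equals $\exp(\sum_{k\ge1}g_kx^k/k!)$, where $g_k$ is the total weight of the pairs that act transitively on $k$ points.

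We have $g_1=|a|^2+\sigma^2$, where $\sigma^2$ is the variance of the diagonal entries. For $k\ge2$, a pair has weight zero if some edge $\{i,j\}$ is used exactly once. The transitive pairs that remain are of three kinds.
\begin{itemize}
\item One of the permutations has a cycle of length at least three. The other must use every edge of this cycle, so it contains the same cycle or its reverse. There are $2(k-1)!$ such pairs, and each weight has modulus at most $1$.
\item Both are involutions without fixed points, and their transpositions form an alternating cycle. For $k=2$ the weight is $\E|\xi|^4$. For even $k\ge4$ there are $(k-1)!$ such pairs, each of weight $1$.
\item Both are involutions, and their transpositions form an alternating path. Each edge has weight $1$, and each endpoint has weight $a$ or $\bar a$. The total weight is $k!\,|a|^2$ for odd $k$ and $k!\,\Re a^2$ for even $k$.
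\end{itemize}
The paths, together with the term $|a|^2$ in $g_1$, contribute
\[
\frac{|a|^2x+(\Re a^2)x^2}{1-x^2}=(\Re a)^2\frac x{1-x}+(\Im a)^2\frac x{1+x}.
\]
The remaining terms form $G$, and $|G(x)|\le\sigma^2+\frac12\E|\xi|^4+3\sum_{k\ge3}|x|^k/k$.
\end{proof}

Let $z\notin[-2i,2i]$, and write $z=w^{-1}-w$ with $w=\sqrt\tau e^{i\theta}$ and $0<\tau<1$. Then
\[
(\Re z)^2=\frac{(1-\tau)^2}{\tau}\cos^2\theta,\qquad(\Im z)^2=\frac{(1+\tau)^2}{\tau}\sin^2\theta .
\]
On the circle $|x|=\tau$, the real parts of $x/(1-x)$ and $x/(1+x)$ are both largest at $x=\tau$. At that point
\[
(\Re z)^2\frac\tau{1-\tau}+(\Im z)^2\frac\tau{1+\tau}=1-\tau\cos2\theta=1-\Re w^2 .
\]
Apply Lemma \ref{lem:egf} with $a=z\sqrt n$. Cauchy's estimate on this circle and Stirling's formula give
\[
\E|P_n(z)|^2=\frac{f_n}{n^n}\le\frac{C\,n!}{n^n(1-\tau)^3}\,\tau^{-n}e^{n(1-\Re w^2)}\le\frac{C\sqrt n}{(1-\tau)^3}\,e^{2nV_H(z)},
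\]
where $C$ does not depend on $z$. This is (A1), and the theorem follows.\qed

\begin{thebibliography}{99}
\bibitem{AA} S. Aaronson and A. Arkhipov, The computational complexity of linear optics, \emph{Theory Comput.} 9 (2013).
\bibitem{AS} S. Aida and D. Stroock, Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities, \emph{Math. Res. Lett.} 1 (1994).
\bibitem{BSS} H.-P. Blatt, E. B. Saff and M. Simkani, Jentzsch--Szeg\H{o} type theorems for the zeros of best approximants, \emph{J. London Math. Soc.} 38 (1988).
\bibitem{CCL} E. A. Carlen, M. C. Carvalho and M. Loss, Determination of the spectral gap for Kac's master equation and related stochastic evolution, \emph{Acta Math.} 191 (2003).
\bibitem{E} C.-G. Esseen, On the concentration function of a sum of independent random variables, \emph{Z. Wahrsch. Verw. Gebiete} 9 (1968).
\bibitem{For} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton University Press, 2010.
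\bibitem{F} Y. V. Fyodorov, On permanental polynomials of certain random matrices, \emph{Int. Math. Res. Not.} (2006).
\bibitem{GK} F. G\"otze and H. K\"osters, On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix, \emph{Comm. Math. Phys.} 285 (2009).
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, Exponential anticoncentration of the permanent, preprint, 2025.
\bibitem{K} Z. Kabluchko, Critical points of random polynomials with independent identically distributed roots, \emph{Proc. Amer. Math. Soc.} 143 (2015).
\bibitem{KL} F. Koehler and P. K. Leung, Anticoncentration of the permanent in Ginibre ensembles, preprint, 2026.
\bibitem{KS} M. Kwan and L. Sauermann, On the permanent of a random symmetric matrix, \emph{Selecta Math.} 28 (2022).
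\bibitem{M} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.
\bibitem{N} S. Nezami, Permanent of random matrices from representation theory: moments, numerics, concentration, and comments on hardness of boson-sampling, preprint, 2021.
\bibitem{R} T. R. Reddy, Limiting empirical distribution of zeros and critical points of random polynomials agree in general, arXiv preprint, 2016.
\bibitem{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.
\bibitem{TV1} T. Tao and V. Vu, On the permanent of random Bernoulli matrices, \emph{Adv. Math.} 220 (2009).
\bibitem{TV2} T. Tao and V. Vu, Random matrices: universality of ESDs and the circular law (with an appendix by M. Krishnapur), \emph{Ann. Probab.} 38 (2010).
\bibitem{Z} M. R. Zirnbauer, Supersymmetry for systems with unitary disorder: circular ensembles, \emph{J. Phys. A} 29 (1996).
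\end{thebibliography}
\end{document}
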